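\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{Prp}{Proposition}[section]
\newtheorem{Lem}[Prp]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prp]{Definition}
\newtheorem{Exa}[Prp]{Example}
\newtheorem*{remark}{Remark}
\newenvironment{Thm}[2]{\par\bigskip\noindent{\bf THEOREM #1: }{\sc #2}\par\nobreak\noindent\itshape}{\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}[1]{\mathbb{Z}/#1\mathbb{Z}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\eps}{\varepsilon}
\title{Large finite abelian subgroups of the Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
\emph{We describe, in every dimension $n$, the conjugacy classes of the finite abelian subgroups of the Cremona group which contain $(\Z{m})^{n-1}$ for some large $m$. As in the plane, the answer depends on the parity of the order.}

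\subsection{Two basic examples}
The Cremona group $\Cr_n$ is the group of $\C$-automorphisms of the field $\C(x_1,\dots,x_n)$. Its simplest finite subgroups are the \emph{diagonal} ones, which multiply the coordinates by roots of unity. A subgroup conjugate to one of these is \emph{diagonalisable}.

The group $(\Z{m})^{n-1}$ also acts on every conic bundle
\[ f(x_1^m,\dots,x_{n-1}^m)\,u^2+g(x_1^m,\dots,x_{n-1}^m)\,v^2=1, \]
and gives a subgroup of $\Cr_n$ when this variety is rational. For $n=2$ it is always rational, by Tsen's theorem. For $n\geq 3$, deciding rationality is the main difficulty. If $f$ and $g$ omit some of the variables, the variety is a product with a projective space, and the classical rigidity theorems do not apply to it.

\subsection{Earlier results}
\begin{itemize}
\item In the plane, the elements of prime order were classified in \cite{BaB,dF,BeB}, and the finite subgroups were studied in \cite{DI}. J.~Blanc listed the finite abelian subgroups in \cite{Bl1} and completed the cyclic case in \cite{Bl2}. By \cite[Theorem 1]{Bl1}, an element of odd order $m>15$ is diagonalisable, whereas each even order gives infinitely many conjugacy classes.\\
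\emph{Theorem 1 extends this dichotomy to all dimensions.}
\item K.~Loginov \cite{Lo} determined the finite abelian subgroups of $\Cr_3$ up to isomorphism.
\item Following the method of Yu.~Prokhorov and C.~Shramov \cite{PS}, J.~Xu \cite{Xu} produced tori from large finite groups. He proved that a rationally connected $n$-fold with a faithful birational action of $(\Z{p})^n$, for a large prime $p$, is rational.\\
\emph{We treat the rank $n-1$, where rational connectedness is no longer enough.}
\item V.~Popov \cite{Po1,Po2} showed that the tori of dimension at least $n-2$ in $\Cr_n$ are conjugate to diagonal ones, and that this fails in dimension $n-3$ when $n\geq5$.
\item V.~Sarkisov \cite{Sa} proved that a standard conic bundle $X\to Y$ with discriminant $\Delta$ is not rational if $|4K_Y+\Delta|\neq\emptyset$. Stable irrationality is known for very general members of many families \cite{HKT}. The irrationality of $X\times\PP^1$ is proved in \cite{CKPZ} for a class of conic bundles over surfaces.\\
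\emph{Theorem 3 applies to $X\times\PP^k$ for any $k$, and to every $X$ whose discriminant is large enough in terms of the dimension.}
\end{itemize}

\subsection{The methods}
\begin{itemize}
\item The equivariant minimal model program and the boundedness of Fano varieties reduce the problem to conic bundles over a torus (Sections \ref{Sec:Tori} and \ref{Sec:Conic}).
\item The main step is an irrationality criterion (Section \ref{Sec:Split}). We compare fibrations by moving along the boundary of the pseudo-effective cone, as in the Sarkisov program of \cite{HM,SC}. The idea of bounding the links is taken from \cite{BLZ,BCDP}. We add to it an induction on the dimension, in which the degenerate fibres of one fibration become a boundary divisor on its base.
\item Groups are distinguished by their fixed components (Section \ref{Sec:Inv}). This combines the determinant of Z.~Reichstein and B.~Youssin \cite{RY} with the idea of incompressible symbols of \cite{KT}.
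\end{itemize}

\subsection{The results}
A finite abelian group of birational maps is \emph{anisotropic} if it commutes with no non-trivial rational action of $\C^*$.

\begin{Thm}{A}{Classification of large finite abelian groups}
For each $n\geq2$ there is an integer $m(n)$ such that the following holds for every finite abelian group $G$ containing $(\Z{m})^{n-1}$, with $m>m(n)$.
\begin{enumerate}
\item Every embedding $G\to\Cr_n$ is conjugate to one of the form
\[(\rho,\chi_1,\dots,\chi_{n-e}):G\longrightarrow\Cr_e\times(\C^*)^{n-e},\qquad 0\leq e\leq n,\]
where $G_0=\rho(G)$ is anisotropic. In suitable coordinates, exactly one of the following occurs:
\begin{itemize}
\item[\fbox{\upshape T}] $e=0$, so that $G$ is diagonal.
\item[\fbox{\upshape J}] $e\geq1$, and $G_0$ preserves the fibration $(x_1,\dots,x_{e-1},z)\mapsto(x_1,\dots,x_{e-1})$.
\item[\fbox{\upshape Q}] $e\geq3$, and $G_0$ preserves the fibration
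\[(x_1,\dots,x_{e-2},u,v)\mapsto\big(x_1,\dots,x_{e-2},(u^2-av^2)/b\big),\]
where $a,b\in\C(x_1,\dots,x_{e-2})^*$ and $a$ is not a square.
\end{itemize}
\item In cases {\upshape J} and {\upshape Q}, the group $G_0$ has even order and preserves no other fibration in rational curves. It acts diagonally on the base, with kernel contained in $(\Z{2})^2$.
\item Two embeddings as in assertion $1$ are conjugate in $\Cr_n$ if and only if $e=e'$, the actions $\rho$ and $\rho'$ are conjugate by a birational map respecting the fibrations (no condition if $e=0$), and
\[\chi_1\wedge\dots\wedge\chi_{n-e}=\pm\,\chi'_1\wedge\dots\wedge\chi'_{n-e}\quad\text{in }\textstyle\bigwedge^{n-e}\mathrm{Hom}(\ker\rho,\C^*).\]
\end{enumerate}
\end{Thm}
\begin{remark}
For $n=2$, case J consists of de Jonqui\`eres groups. Case Q has no counterpart in the plane, but it occurs in dimension $3$ (Example \ref{Exa:Q}).
\end{remark}

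\begin{Thm}{1}{Odd and even orders}
Let $n\geq2$.
\begin{itemize}
\item A finite abelian subgroup of $\Cr_n$ of odd order which contains $(\Z{m})^{n-1}$, with $m>m(n)$, is diagonalisable. Two such groups are conjugate if and only if they are isomorphic.
\item The subgroups of $\Cr_n$ isomorphic to $(\Z{m})^{n-1}$ form a single conjugacy class if $m>m(n)$ is odd, and infinitely many classes if $m$ is even.
\end{itemize}
\end{Thm}

\begin{Thm}{2}{The rank $n-1$ cannot be lowered}
For all $n\geq5$ and $m\geq2$, the group $\Cr_n$ contains a subgroup isomorphic to $(\Z{m})^{n-2}$ which is not diagonalisable.
\end{Thm}

\begin{Thm}{3}{Fibrations with many non-split fibres}
For each $n$ there is a rational number $\eta_n\in(0,\frac12]$ with the following property. Let $X$ be $\PP^n$, or any Fano $n$-fold with canonical singularities. Let $X\dashrightarrow Y$ be a dominant map with rationally connected general fibre, where $Y$ is smooth, projective and not a point. Let $\Delta\subset Y$ be a normal crossing divisor whose components are non-split in $\C(X)$ (Definition \ref{Def:split}). Then $K_Y+\eta_n\Delta$ is not pseudo-effective.

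In particular, if $X_0\to Y$ is a standard conic bundle of dimension $n-k$ with discriminant $\Delta$, and $K_Y+\eta_n\Delta$ is pseudo-effective, then $X_0\times\PP^k$ is not rational.
\end{Thm}

\begin{Thm}{4}{Fano varieties with a large finite group of birational maps}
A Fano $n$-fold with canonical singularities whose group of birational maps contains $(\Z{m})^{n-1}$, with $m>m(n)$, is rational.
\end{Thm}

\begin{remark}
The numbers $m(n)$ and $\eta_n$ come from boundedness theorems, and we do not compute them. We do not know whether $m(n)$ can be chosen independently of $n$. The ranks smaller than $n-1$ in dimensions $3$ and $4$ are not treated here.
\end{remark}

\section{Some facts about fibrations and minimal models}
\emph{We fix the terminology, state the boundedness theorems that we use, and explain how to pass from one fibration to another.}

\subsection{Terminology}
Function fields are finitely generated over $\C$, their \emph{dimension} is the transcendence degree, and their \emph{models} are normal and projective. A \emph{contraction} is a surjective morphism with connected fibres between normal projective varieties. Its \emph{general fibre} means the geometric generic fibre. A \emph{birational contraction} is a birational map whose inverse contracts no divisor.

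An extension $L/B$ is \emph{rationally connected} if $B$ is algebraically closed in $L$ and the general fibre is rationally connected. Then $M/B$ is rationally connected for each intermediate field $M$. The property is transitive by \cite{GHS}, and a klt Fano variety is rationally connected \cite{Zh}.

A pair is \emph{$\eps$-lc} if its log discrepancies are at least $\eps$. A Weil $\Q$-divisor is \emph{big} if it is $\Q$-linearly equivalent to the sum of an ample and an effective divisor. The letters $\eps,\delta,\eta$ denote rational numbers in $(0,\frac12]$. We use the minimal model program of \cite{BCHM}, and its equivariant form \cite{Pr}.

\begin{Def}
Let $\Sigma$ be a reduced divisor on a normal projective variety $V$. We say that $(V,\Sigma)$ is \emph{$\eps$-Fano} if there is a big $\Q$-divisor $\Theta\geq\eps\Sigma$ such that $(V,\Theta)$ is $\eps$-lc and $K_V+\Theta\sim_\Q0$. A point is $\eps$-Fano.
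\end{Def}

Birational contractions preserve this property, as one sees by pushing $\Theta$ forward. Such a variety $V$ is of Fano type. It therefore has a small $\Q$-factorialisation, and its anticanonical model is an $\eps$-lc Fano variety with the same anti-pluricanonical sections.

\subsection{Boundedness}
The following theorems are due to C.~Birkar. The varieties are projective, of dimension at most $d$, over an algebraically closed field of characteristic zero. The bounds, and the numbers $t,\delta>0$, depend only on $d$, $r$ and $\eps$.
\begin{itemize}
\item[(B1)] If $(V,0)$ is $\eps$-Fano, then $V$ has a very ample divisor of bounded degree. If $(V,\eps\Sigma)$ is $\frac12$-lc and $-(K_V+\eps\Sigma)$ is ample, then a bounded multiple of this divisor embeds $V$ and $\Sigma$, with bounded degrees, in a projective space of bounded dimension. (These are the usual forms of \cite[Theorem 1.1 and Corollary 1.2]{Bi2}.)
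\item[(B2)] If $V$ is an $\eps$-lc Fano variety, then $|{-lK_V}|$ defines a birational map for some bounded $l$ \cite[Theorem 1.2]{Bi1}.
\item[(B3)] Let $(V,\Theta)$ be $\eps$-lc, let $H$ be very ample of degree at most $r$, and let $D\geq0$ be $\Q$-Cartier. If $H-\Theta$ and $H-D$ are pseudo-effective, then $(V,\Theta+tD)$ is log canonical \cite[Theorem 1.8]{Bi2}.
\end{itemize}
In the next two statements, $(V,\Theta)$ is $\eps$-lc, $f:V\to V'$ is a contraction, $V$ is of Fano type over $V'$, and $K_V+\Theta\sim_\Q f^*N$.
\begin{itemize}
\item[(B4)] Let $H$ be very ample on $V'$, of degree at most $r$, with $H-N$ ample. Then $V$ has a very ample divisor for which both $V$ and the union of the components of $\Theta$ of coefficient at least $\eps$ have bounded degree \cite{Bi3}.
\item[(B5)] The generalised pair $(V',B'+M')$ given by the canonical bundle formula, for which $K_{V'}+B'+M'\sim_\Q N$, is generalised $\delta$-lc \cite[Theorem 1.1]{Bi4}.
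\end{itemize}

\subsection{Passing from one fibration to another}\label{Sec:Critical}
Let $W$ be smooth and projective. Let $\Phi$ be a simple normal crossing $\Q$-divisor with coefficients in $[0,\frac12]$, such that $K_W+\Phi$ is not pseudo-effective. An ample $\Q$-divisor $A$ is \emph{critical} if $D_A=K_W+\Phi+A$ is pseudo-effective but not big.

By \cite{BCHM}, the divisor $D_A$ then has a log terminal model $X$, on which it is semiample and defines a contraction $X\to R$ with $\dim R<\dim W$. The field $L_A=\C(R)$ is generated by the quotients of sections of multiples of $D_A$, and is algebraically closed in $\C(W)$. Choosing $A$ general in its class, with coefficient at most $\frac12$, we see that
\begin{equation}\label{eq:fibre}
\begin{array}{c}\text{the general fibre $V$ of $X\to R$ carries a big divisor $\Theta\geq\Phi_X|_V$}\\ \text{such that $(V,\Theta)$ is $\frac12$-lc and $K_V+\Theta\sim_\Q0$.}\end{array}
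\end{equation}
The same holds for every weak log canonical model $X$ of $D_A$.

\begin{Lem}\label{Lem:chain}\
\begin{enumerate}
\item Let $W\to Z$ be a contraction over which $K_W+\Phi$ is not pseudo-effective, and let $A$ be an ample $\Q$-divisor. Let $t$ be the least number such that $K_W+\Phi+tA$ is pseudo-effective over $Z$, and let $Z'\to Z$ be the ample model of this divisor over $Z$. If $H$ is the pull-back of a sufficiently ample divisor of $Z$, then $tA+H$ is critical and $L_{tA+H}=\C(Z')$.
\item Any two critical divisors $A,A'$ are joined by a finite sequence of critical $\Q$-linear combinations of $A$ and $A'$ with the following property. The fields of two consecutive terms are, in some order, $\C(Z')$ and $\C(R)$, where $W\dashrightarrow X$ is a birational contraction, $X\to Z'\to R$ are contractions, and $X\to R$ satisfies \eqref{eq:fibre}.
\end{enumerate}
\end{Lem}
\begin{proof}
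The number $t$ is rational \cite[Corollary 1.1.7]{BCHM}. On a log terminal model over $Z$, the divisor $K_W+\Phi+tA+H$ becomes the pull-back of an ample divisor of $Z'$, and $\dim Z'<\dim W$. This gives assertion 1.

In the quadrant $\{sA+s'A'\mid s,s'\geq0\}$, each ray contains exactly one point at which the adjoint divisor is pseudo-effective and not big. By \cite[Corollary 1.1.5]{BCHM}, these points form a broken line from $A$ to $A'$ with finitely many vertices, all rational, and finitely many log terminal models suffice along it.

Let $(A_s)_{0\leq s\leq1}$ be an edge and write $D_s=D_{A_s}$. For rational $s,s'\in(0,1)$, the divisor $D_s$ is $\Q$-linearly equivalent to a positive multiple of $D_{s'}$ plus an effective divisor. So $L_{A_s}$ does not depend on $s\in(0,1)\cap\Q$.

One variety $X$ is a log terminal model for a sequence of values $s\to0$. It is then a weak log canonical model for all $s$ in an interval $[0,2s_1]$, with $s_1>0$ rational. On $X$, the divisor $D_{s_1}$ is the mean of the nef divisors $D_0$ and $D_{2s_1}$, so each curve contracted by $D_{s_1}$ is contracted by $D_0$. This gives $X\to Z'\to R$ with $\C(Z')=L_{A_{s_1}}$ and $\C(R)=L_{A_0}$. The other end of the edge is treated in the same way.
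\end{proof}

\section{Fibrations with many non-split fibres}\label{Sec:Split}
\emph{We show that a fibration with enough non-split fibres factors through every Fano fibration of the same field. No group appears in this section.}

\medskip
Let $Y$ be smooth and projective, let $B=\C(Y)$, and let $\Delta\subset Y$ be a reduced normal crossing divisor. The following notion goes back to A.~Skorobogatov \cite{Sk}.

\begin{Def}\label{Def:split}
Let $L\supset B$ be a function field and $\Gamma\subset Y$ a prime divisor. A prime divisor $E$ on a model of $L$ is \emph{split over $\Gamma$} if the valuation $\mathrm{ord}_E$ restricts to $\mathrm{ord}_\Gamma$ on $B$, and $\C(\Gamma)$ is algebraically closed in $\C(E)$. If no model of $L$ has such a divisor, $\Gamma$ is \emph{non-split in $L$}.

For a model $X$ of $L$, let $\Sigma_X$ be the sum of the prime divisors of $X$ that are split over some component of $\Delta$. A contraction $X\to Z$ with general fibre $V$ is \emph{$\eps$-Fano} if $(V,\Sigma_X|_V)$ is $\eps$-Fano.
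\end{Def}

The sum $\Sigma_X$ is finite, since it lies in the preimage of $\Delta$. It is compatible with birational contractions. We do not assume that $\C(Z)$ contains $B$.

We need the following lemma, which is proved in the Appendix.

\begin{Lem}\label{Lem:base}
Given $d$ and $\eps$, there is $\delta=\delta(d,\eps)$ with the following property. Let $(V,\Sigma)$ be $\eps$-Fano of dimension at most $d$, let $f:V\to V'$ be a contraction, and let $\Sigma'$ be a reduced divisor on $V'$. Suppose that over the generic point of each component of $\Sigma'$, the fibre of $f$ is contained in $\Sigma$ or is not geometrically integral. Then $(V',\Sigma')$ is $\delta$-Fano.
\end{Lem}

\begin{Prp}\label{Prp:main}
Given $d$ and $\eps$, there is $\eta=\eta(d,\eps)$ with the following property. Suppose that $K_Y+\eta\Delta$ is pseudo-effective. Let $L/B$ be rationally connected with $\dim L\leq d$, let $X$ be a model of $L$, and let $X\to Z$ be an $\eps$-Fano contraction. Then $B\subset\C(Z)$.
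\end{Prp}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Put
\[\delta=\delta(d,\eps/2),\qquad \eta=\min\{\eps/2,\ \eta(d-1,\delta)\}.\]
Let $V$ be the general fibre of $X\to Z$, with its divisor $\Theta\geq\eps\Sigma_X|_V$. If $V$ is a point, then $\C(Z)=L$ and we are done. So assume $\dim V>0$.

Take a smooth model $W$ of $L$ which maps to $X$ and to $Y$, and on which the preimage of $\Delta$ has simple normal crossings. Put $\Phi=\frac\eps2\Sigma_W$. The divisor induced by $K_W+\Phi$ on $V$ is equivalent to $\frac\eps2\Sigma_X|_V-\Theta\leq-\frac12\Theta$. Hence $K_W+\Phi$ is not pseudo-effective over $Z$.

If $L=B$, then $\Sigma_W$ is the strict transform of $\Delta$. As $\eta\leq\frac12$, the pair $(Y,\eta\Delta)$ is canonical. So $K_W+\eta\Sigma_W$ is pseudo-effective, and so is $K_W+\Phi$, a contradiction. Thus the general fibre of $W\to Y$ has positive dimension. It is rationally connected and does not meet $\Phi$, so $K_W+\Phi$ is not pseudo-effective over $Y$ either.

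\medskip
\emph{Step 1. Let $X'\to Z'\to R$ be contractions, where $X'$ is a model of $L$ and $\dim Z'<\dim L$. If $X'\to R$ is $\frac\eps2$-Fano and $B\subset\C(Z')$, then $B\subset\C(R)$.}

Let $E$ be a component of $\Sigma_{Z'}$. If the fibre of $X'\to Z'$ over the generic point of $E$ is geometrically integral, its closure is a prime divisor split over the same component of $\Delta$ as $E$. It is then contained in $\Sigma_{X'}$. We may therefore apply Lemma \ref{Lem:base} to the general fibres over $R$, and we find that $Z'\to R$ is $\delta$-Fano. The extension $\C(Z')/B$ is rationally connected and $\dim Z'\leq d-1$, so the induction hypothesis gives $B\subset\C(R)$.

\medskip
\emph{Step 2. For every critical divisor $A$ on $(W,\Phi)$, we have $B\subset L_A$.}

This holds for one critical divisor, by Lemma \ref{Lem:chain}(1) applied to $W\to Y$. Join it to $A$ as in Lemma \ref{Lem:chain}(2). When the field increases, it still contains $B$. When it decreases, it still contains $B$ by Step 1, because \eqref{eq:fibre} says that the contraction onto $R$ is $\frac\eps2$-Fano.

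\medskip
\emph{Step 3. Conclusion.}

Run a $(K_W+\Phi)$-minimal model program over $X$. It ends with a model $X^+$ on which $K_{X^+}+\Phi_{X^+}$ is nef over $X$. We check that $X^+\to Z$ is $\frac\eps2$-Fano.

Let $g:V^+\to V$ be the morphism between the general fibres. Let $\Psi\geq\frac\eps2\Sigma_X|_V$ be a divisor with $K_V+\Psi$ $\Q$-Cartier, and write $g^*(K_V+\Psi)=K_{V^+}+\Psi^+$. The negativity lemma gives $\Psi^+\geq\Phi_{X^+}|_{V^+}$. This applies to $\Psi=\Theta$, so it remains to see that $\Theta^+$ is big. Write $\Theta\sim_\Q H+E$ with $H$ ample and $E\geq0$, and take $\Psi=\frac12(\Theta+E)$. Then $\Theta^+\sim_\Q\Psi^++\frac12g^*H$ with $\Psi^+\geq0$, as required.

Let $A_0$ be an ample $\Q$-divisor on $W$, so small that the steps of $W\dashrightarrow X^+$ are $(K_W+\Phi+sA_0)$-negative for all $s\in[0,1]$. Add to $A_0$ the pull-back of an ample divisor of $X$, to obtain $A$ with $K_W+\Phi+A$ big. The steps are then $(K_W+\Phi+sA)$-negative for all $s\in[0,1]$.

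Let $t<1$ and $Z'\to Z$ be given by Lemma \ref{Lem:chain}(1). Continuing from $X^+$, we reach a log terminal model $X'$ of $K_W+\Phi+tA$ over $Z$, with contractions $X'\to Z'\to Z$. Since $X^+\dashrightarrow X'$ is a birational contraction over $Z$, the contraction $X'\to Z$ is $\frac\eps2$-Fano. Step 2 gives $B\subset\C(Z')$, and Step 1 gives $B\subset\C(Z)$.
\end{proof}

\begin{Lem}\label{Lem:Brauer}
If $\alpha\in\Br(B)$ becomes trivial in $L$, then every prime divisor $\Gamma$ along which $\alpha$ ramifies is non-split in $L$.
\end{Lem}
\begin{proof}
Suppose that $E$ is split over $\Gamma$. The residue of $\alpha_L$ along $E$ is the image of the residue of $\alpha$ under $H^1(\C(\Gamma),\Q/\mathbb{Z})\to H^1(\C(E),\Q/\mathbb{Z})$. This map is injective, because $\C(\Gamma)$ is algebraically closed in $\C(E)$. So $\alpha_L\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Put $\eta_n=\eta(n,\frac12)$. We have $\Sigma_X=0$, and the contraction of $X$ to a point is $\frac12$-Fano: take $\Theta=\frac1lD$ with $D\in|{-lK_X}|$ general and $l$ sufficiently divisible. If $K_Y+\eta_n\Delta$ were pseudo-effective, Proposition \ref{Prp:main} would give $\C(Y)=\C$.

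The discriminant of a standard conic bundle is the ramification divisor of the class of its generic fibre. So the last assertion follows from Lemma \ref{Lem:Brauer}.
\end{proof}

\section{Finite abelian groups and tori}\label{Sec:Tori}
\emph{We show that a large abelian group acts diagonally on a large subfield. The arguments are variants of those of \cite{PS,Xu}. In this section, $G$ is a finite abelian group of $\C$-automorphisms of a function field $K$.}

\medskip
An \emph{eigenvector} is an element $z\in K^*$ such that $g(z)\in\C^*z$ for all $g\in G$.

\begin{Lem}\label{Lem:iso}
The group $G$ fails to be anisotropic if and only if $K=K_1(z)$, where $K_1$ is $G$-stable and $z$ is an eigenvector transcendental over $K_1$.
\end{Lem}
\begin{proof}
Suppose that $\C^*$ acts non-trivially and commutes with $G$. Dividing by the kernel, we may assume that it acts faithfully. By Rosenlicht's theorem and Hilbert 90, we have $K=K_1(z)$, where $K_1$ is the field of invariants and $z$ has weight $1$. The group $G$ preserves $K_1$ and the $\C$-vector space $K_1z$, in which it has an eigenvector. The converse is clear.
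\end{proof}

\begin{Lem}\label{Lem:torus}
Given $d$ and $\eps$, there is a number $c$ with the following property. Let $M\subset K$ be $G$-stable and algebraically closed in $K$. Let $V$ be a normal projective $M$-variety of dimension at most $d$, with function field $K$, on which $G$ acts by semilinear automorphisms preserving a reduced divisor $\Sigma$. Suppose that $(V,\eps\Sigma)$ is $\frac12$-lc, that $-(K_V+\eps\Sigma)$ is ample, and that the kernel $G'$ of the action on $M$ has order greater than $c$. Then there is a non-trivial action of $\mathbb{G}_m$ on $V$ over $M$ which preserves $\Sigma$ and commutes with $G$.
\end{Lem}
\begin{proof}
By (B1), a space $E=H^0(V,-l(K_V+\eps\Sigma))$ of bounded dimension embeds $V$, and both $V$ and $\Sigma$ are cut out by equations of some bounded degree $j$. The group $G$ acts semilinearly on $E$. Decompose $E=\bigoplus E_\chi$ according to the characters of $G'$. As $G$ is abelian, it preserves each $E_\chi$.

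Let $D$ be the split torus which acts by a scalar on each $E_\chi$. Its $\C$-points commute with $G$ and contain $G'$. Let $D'\subset D$ be the stabiliser of the parts of degree $j$ of the ideals of $V$ and $\Sigma$. It is defined by equalities between weights of Pl\"ucker coordinates. There are only finitely many possible systems of such equalities, so the number of components of $D'$ is at most some constant $c$.

Since $G'\subset D'$ and $|G'|>c$, the identity component of $D'$ acts non-trivially on $V$. It is a split torus, and we take a suitable one-parameter subgroup.
\end{proof}

\begin{Lem}\label{Lem:coord}
For each $n$ there is a number $c$ with the following property. If $K/\C$ is rationally connected of dimension at most $n$, there are algebraically independent eigenvectors $x_1,\dots,x_r$, with $r\geq0$, such that $K/\C(x_1,\dots,x_r)$ is rationally connected and at most $c$ elements of $G$ fix all the $x_i$.
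\end{Lem}
\begin{proof}
We use induction on $n$, the case $K=\C$ being trivial. If $K=K_1(z)$ as in Lemma \ref{Lem:iso}, we add $z$ to the eigenvectors found for the image of $G$ acting on $K_1$.

Otherwise, take a $G$-equivariant Mori fibre space $X\to Z$ with $X$ a terminal model of $K$. Its generic fibre is a terminal Fano variety. By Lemma \ref{Lem:torus}, the kernel of the action on $\C(Z)$ has bounded order. The eigenvectors found for $\C(Z)$ are then suitable for $K$.
\end{proof}

\section{A conjugacy invariant}\label{Sec:Inv}
\emph{We show that the anisotropic fixed components of maximal dimension are seen on every smooth model.}

\medskip
Let a finite abelian group $G$ act faithfully on a smooth projective variety $X$. Let $H\subset G$ be a subgroup whose minimal number of generators is $k$. The group $H$ acts faithfully on the normal bundle of each component $Z$ of $X^H$, so $Z$ has codimension at least $k$. If equality holds, the normal weights $\chi_1,\dots,\chi_k$ generate $\mathrm{Hom}(H,\C^*)$ and are therefore distinct.

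\begin{Def}
The set $I_H(X)$ consists of the pairs $([Z],\pm\chi_1\wedge\dots\wedge\chi_k)$, where $Z$ is a $G$-stable component of $X^H$ of codimension $k$ on which the image of $G$ is anisotropic, and $[Z]$ is its $G$-birational class.
\end{Def}

\begin{Lem}\label{Lem:inv}
The set $I_H(X)$ is invariant under $G$-equivariant birational maps.
\end{Lem}
\begin{proof}
By equivariant weak factorisation \cite{AKMW}, it suffices to treat the blow-up $X'\to X$ of a smooth $G$-stable centre $C$, with normal bundle $N$. The components of $X'^H$ are of two kinds. First, there are the strict transforms of the components of $X^H$ not contained in $C$, and these keep their weights. Secondly, there are the bundles $\PP(N_\chi)$, where $N_\chi$ is a non-zero eigenbundle of $N$, of non-trivial weight $\chi$, over a component $F$ of $C^H$.

Suppose that $F$ is $G$-stable and $N_\chi$ has rank at least $2$. The rational sections of $N_\chi$ are spanned by eigenvectors of $G$, so there is a basis over $\C(F)$ made of eigenvectors. By Lemma \ref{Lem:iso}, the action on $\PP(N_\chi)$ is not anisotropic.

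So a component of the second kind contributes only if it is isomorphic to $F$, and $F$ is then a component of $X^H$ of codimension $k$. Conversely, if such a component lies in $C$, its weights are distinct, and each of the bundles $\PP(N_\chi)$ over it is $G$-isomorphic to it. The new weights are obtained by replacing each weight $\chi'\neq\chi$ of $N$ by $\chi'-\chi$. This does not change the exterior product.
\end{proof}

\section{The anisotropic groups}\label{Sec:Conic}
\emph{We describe the anisotropic part of a large group. It acts on a unique conic bundle, whose Brauer class is found with the help of Theorem 3.}

\medskip
Let $c$ be an integer at least as large as the constants of Lemma \ref{Lem:torus} (for $d=n$ and $\eps=\eta_n$) and of Lemma \ref{Lem:coord}. We put
\[m(n)=4c^2.\]
Throughout this section, $K$ is the function field of a Fano $n$-fold with canonical singularities. The finite abelian group $G$ acts faithfully on $K$ and contains $P\cong(\Z{m})^{n-1}$, with $m>m(n)$.

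For a $G$-stable subfield $M$, let $\nu(M)$ be the order of the image of $P$ in $\mathrm{Aut}(M)$. If $r\leq\dim M$ is the number of eigenvectors given for $M$ by Lemma \ref{Lem:coord}, and $z$ is any eigenvector, then
\begin{equation}\label{eq:count}
\nu(M)\leq c\,m^{r},\qquad \nu(M(z))\leq m\,\nu(M).
\end{equation}
Applying Lemma \ref{Lem:iso} repeatedly, we write
\[K=K_0(z_1,\dots,z_k),\qquad e=\dim K_0=n-k,\]
where the $z_i$ are eigenvectors, $K_0$ is $G$-stable, and the image $G_0$ of $G$ in $\mathrm{Aut}(K_0)$ is anisotropic. By \eqref{eq:count}, we have $\nu(K_0)\geq m^{e-1}$. We fix any such decomposition and assume that $e\geq1$.

\subsection{The invariant conic bundle}
\begin{Lem}\label{Lem:conic}\
\begin{enumerate}
\item The field $K_0$ is the function field of a conic over $L=\C(x_1,\dots,x_{e-1})$, for some eigenvectors $x_i$.
\item The kernel of the action of $G_0$ on $L$ is contained in $(\Z{2})^2$.
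\item The minimal number of generators of $H=\ker(G\to G_0)$ is $k$.
\end{enumerate}
\end{Lem}
\begin{proof}
Apply Lemma \ref{Lem:coord} to $K_0$. If $r=e$, the group $G_0$ is diagonal, which is excluded. As $m^{e-1}\leq\nu(K_0)\leq cm^r$, we get $r=e-1$. This gives assertion 1.

Suppose that the kernel contains an element of order at least $3$. It has two geometric fixed points on the conic, with distinct tangent eigenvalues $\zeta^{\pm1}\in\C$. Each point is therefore defined over $L$ and preserved by $G_0$. So $K_0=L(z)$ and $G_0$ preserves $Lz$, contrary to Lemma \ref{Lem:iso}. The kernel is thus an elementary abelian $2$-subgroup of $\mathrm{PGL}_2(\overline L)$, which gives assertion 2.

The group $H$ embeds in $(\C^*)^k$. Moreover $|P\cap H|=m^{n-1}/\nu(K_0)\geq m^k/c>m^{k-1}$, so $P\cap H$ needs $k$ generators.
\end{proof}

\begin{Prp}\label{Prp:unique}
The field $L$ is the only $G_0$-stable subfield over which $K_0$ is the function field of a conic.
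\end{Prp}
\begin{proof}
Let $L'$ be such a subfield. Take a smooth $G_0$-model $W$ of $K_0$ which maps equivariantly to models of $L$ and $L'$, and use Section \ref{Sec:Critical} with $\Phi=0$.

Let $A$ be a $G_0$-invariant critical divisor, with log terminal model $X\to R$. The divisors contracted by $W\dashrightarrow X$ are those in the stable base locus of $K_W+A$. So $G_0$ acts on $X$ by isomorphisms in codimension one. It then acts semilinearly on the anticanonical model of the generic fibre of $X\to R$, which is a $\frac12$-lc Fano variety by \eqref{eq:fibre}. As $G_0$ is anisotropic, Lemma \ref{Lem:torus} gives
\[m^{e-1}\leq\nu(K_0)\leq c\,\nu(L_A)\leq c^2m^{\dim L_A}.\]
Hence $\dim L_A=e-1$.

In a sequence as in Lemma \ref{Lem:chain}(2) between invariant critical divisors, consecutive fields are thus nested, of the same dimension, and algebraically closed in $K_0$. They are equal, so $L_A$ does not depend on $A$. By Lemma \ref{Lem:chain}(1), it contains both $L$ and $L'$, whence $L=L_A=L'$.
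\end{proof}

\subsection{The Brauer class}
Let $\alpha\in\Br(L)$ be the class of the conic. It is invariant under $G$. We refer to \cite{GS} for quaternion algebras and residues.

\begin{Prp}\label{Prp:class}
If $\alpha\neq0$, then $L=M(y)$ and $\alpha=(a,by)$, where $y$ is an eigenvector, $M$ is generated by $e-2$ algebraically independent eigenvectors, $a,b\in M^*$, and $a$ is not a square.
\end{Prp}
\begin{proof}
Consider the $G$-stable subfields $B\subset L$ such that $L=B(y_1,\dots,y_j)$ for some eigenvectors algebraically independent over $B$, and such that $\alpha$ comes from a class $\beta\in\Br(B)$. Choose $B$ of minimal dimension. As $\Br(B)\to\Br(L)$ is injective, $\beta$ is $G$-invariant and has order $2$. In particular $B\neq\C$. By Lemma \ref{Lem:conic}(2) and \eqref{eq:count},
\[\nu(B)\geq \tfrac14\,m^{\dim B}.\]

Let $Y$ be a smooth $G$-model of $B$ on which the ramification divisor $\Delta$ of $\beta$ has simple normal crossings. The extension $K/B$ is rationally connected and kills $\beta$. By Lemma \ref{Lem:Brauer} and Theorem 3, the divisor $K_Y+\eta_n\Delta$ is not pseudo-effective.

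An equivariant minimal model program for this divisor ends with a Mori fibre space $(Y',\eta_n\Delta')\to Z$. The pair is $\frac12$-lc, and $\Delta'$ is the ramification divisor of $\beta$ on $Y'$. Moreover
\[\nu(B)/\nu(\C(Z))\geq m/4c>c.\]
By Lemma \ref{Lem:torus}, the group $\mathbb{G}_m$ acts on the generic fibre, preserves $\Delta'$ and commutes with $G$. We may assume that it acts faithfully. A dense open subset of the complement of $\Delta'$ in the generic fibre is then equivariantly isomorphic to a product $U\times\mathbb{G}_m$. So $B=B_1(y)$, where $B_1$ is $G$-stable, $y$ is an eigenvector, and $\beta$ is unramified at every closed point of $\mathbb{A}^1_{B_1}$ other than $y=0$.

Let $a\in B_1^*$ represent the residue at $y=0$. Faddeev's exact sequence gives
\[\beta=\beta_1+(a,y),\qquad\beta_1\in\Br(B_1).\]
By the minimality of $B$, the element $a$ is not a square. Put $M=B_1(y_1,\dots,y_j)$, so that $L=M(y)$. Over $M((y))$, a quaternion algebra with non-trivial residue $a$ has the form $(a,by)$ with $b\in M^*$. This applies to $\alpha$. As $\Br(M)\to\Br(M((y)))$ is injective, we get $\beta_1=(a,b)$ over $M$, and so $\alpha=(a,by)$.

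Finally $\nu(M)\geq\frac14m^{e-2}>cm^{e-3}$. So Lemma \ref{Lem:coord} gives $e-2$ eigenvectors for $M$, and these generate $M$.
\end{proof}

Consequently, one of the following holds:
\begin{equation}\label{eq:forms}
K_0=L(z),\qquad\text{or}\qquad K_0=M(u,v)\ \text{ with }\ u^2-av^2=by.
\end{equation}
In both cases $K_0$ is rational. In the second case $e\geq3$, since $M$ contains a non-square.

\subsection{The parity of the order}
\begin{Prp}\label{Prp:even}
The order of $G_0$ is even.
\end{Prp}
\begin{proof}
Suppose that it is odd. Then $G_0$ acts faithfully on $L$, by Lemma \ref{Lem:conic}(2). An extension of this action to $K_0$ is the same as a descent of the conic to $L^{G_0}$. The map $\Br(L^{G_0})\to\Br(L)$ is injective on $2$-torsion, so any two descents are isomorphic, and any two extensions are conjugate. It is thus enough to construct one extension which is not anisotropic.

If $\alpha=0$, we let $G_0$ fix $z$ in \eqref{eq:forms}.

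Otherwise, the class of $a$ modulo squares is invariant, being the residue of $\alpha$ at $y=0$. Replacing $a$ by $\prod_{g\in G_0}g(a)$, we may assume that $a$ is invariant. As $|G_0|$ is odd,
\[\alpha=\sum_{g\in G_0}g(\alpha)=\Big(a,\ y\prod_{g\in G_0}g(b)\Big),\]
so we may assume that $b$ is invariant too. The character by which $G_0$ acts on $y$ is the square of a character $\psi$. Extend the action from $M$ to $M(u,v)$ by $g(u)=\psi(g)u$ and $g(v)=\psi(g)v$. This induces the given action on $y=(u^2-av^2)/b$, and it commutes with the action of $\C^*$ which rescales $(u,v)$.
\end{proof}

\begin{Exa}\label{Exa:Q}
Let $m>m(3)$ be odd, and consider the threefold
\[w^2-y^mv^2=(1+x^m)(1-y^m).\]
Its class over $\C(x,y)$ is $(1+x^m,y)\neq0$, so it is rational, as in \eqref{eq:forms}. The group $G=(\Z{m})^2\times\Z{2}$ acts on it, by roots of unity on $x,y$ and by $v\mapsto-v$.

The involution fixes the surface $w^2=(1+x^m)(1-y^m)$. This surface has positive geometric genus, so it appears on every smooth projective model. On a product $S\times\PP^1$ as in Lemma \ref{Lem:iso}, the surface $S$ would be rational and all fixed surfaces would be ruled. Hence $G$ is anisotropic, and it is of type Q. By Proposition \ref{Prp:unique}, no conjugate of $G$ preserves the family of lines through a point of $\PP^3$.
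\end{Exa}

\section{The classification and its consequences}
\emph{We now prove the remaining theorems of the introduction.}

\medskip
We use two facts from \cite{RY}. Two generating $k$-tuples of a finite abelian group are equivalent under $\mathrm{GL}_k(\mathbb{Z})$ if and only if their exterior products agree up to sign. Two diagonal embeddings in $\Cr_n$ are conjugate if and only if their characters satisfy this condition.

\begin{proof}[Proof of Theorem A]
Assertions 1 and 2 follow from Lemma \ref{Lem:conic}, from \eqref{eq:forms}, and from Propositions \ref{Prp:unique} and \ref{Prp:even}. Cases J and Q correspond to $\alpha=0$ and $\alpha\neq0$.

For assertion 3, suppose first that the conditions hold, and put $H=\ker\rho=\ker\rho'$ and $k=n-e$. After a monomial change of $z_1,\dots,z_k$, we have $\chi_i=\chi'_i$ on $H$. Every character of $G/H$ is the character of an eigenvector of $K_0$, by the normal basis theorem. Multiplying the $z_i$ by such eigenvectors, we obtain $\chi_i=\chi'_i$ on $G$.

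Conversely, suppose that the embeddings are conjugate. If $e=e'=0$, we apply \cite{RY}. So assume $e\geq1$. Realise the two actions on $X=X_0\times(\PP^1)^k$ and $X'=X_0'\times(\PP^1)^{k'}$, with $X_0,X'_0$ smooth and projective, and put $H=\ker\rho$. By Lemma \ref{Lem:conic}(3),
\[([X_0],\pm\chi_1\wedge\dots\wedge\chi_k)\in I_H(X).\]
By Lemma \ref{Lem:inv}, this pair is given by a component $Z$ of $X'^H$. The torus $(\C^*)^{k'}$ preserves $Z$ and commutes with $G$, so it acts trivially on $Z$. Hence $Z\subset X_0'\times\{q\}$ for some $q\in\{0,\infty\}^{k'}$, and $e\leq e'$.

By symmetry $e=e'$, so $Z=X_0'\times\{q\}$. Thus $X_0$ and $X_0'$ are $G$-birational, and the exterior products agree up to sign. The birational map respects the fibrations by Proposition \ref{Prp:unique}.
\end{proof}

\begin{proof}[Proof of Theorem 1]
A group of odd order is of type T, by Theorem A(2). A finite subgroup of $(\C^*)^n$ corresponds to a sublattice of $\mathbb{Z}^n$, so isomorphic subgroups are conjugate by a monomial map, by the Smith normal form. This proves the assertions on odd orders.

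Let $m$ be even. By \cite[Theorem 1 and its proof]{Bl1}, there are elements $\sigma\in\Cr_2$ of order $m$ such that $\iota=\sigma^{m/2}$ fixes a curve of arbitrarily large genus $g$. Consider
\[\langle\sigma\rangle\times(\Z{m})^{n-2}\subset\Cr_2\times(\C^*)^{n-2}.\]
By \cite{BP}, we have $H^1(\langle\iota\rangle,\mathrm{Pic}\,X)\cong(\Z{2})^{2g}$ on every smooth projective equivariant model $X$ of this action. A finite group has finitely many involutions, so each conjugacy class accounts for only finitely many values of $g$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We add a symmetry to Popov's example \cite{Po1}. Let $p_0,q_0$ be general polynomials of degrees $2j$ and $3j$, with $j$ large. Put $p=p_0(t^m)$, $q=q_0(t^m)$ and $h=4p^3+27q^2$. The polynomial $h$ has large degree and simple roots, and $x^3+px+q$ is irreducible over $\C(t)$. The threefold
\[y^2-h(t)z^2=x^3+p(t)x+q(t)\]
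is then not rational \cite{BCSS}, whereas its product with $\PP^2$ is rational \cite{SB}. The group $\Z{m}$ acts on it through $t$. Let $D$ be a smooth projective equivariant model. As $D$ is a rationally connected threefold which is not rational, it is not ruled.

For $n\geq5$, the variety $X=D\times(\PP^1)^{n-3}$ is rational. It has a faithful action of $\Z{m}\times H$, where $H=(\Z{m})^{n-3}$ acts diagonally on the last factors. Apply Lemma \ref{Lem:inv} with $G=H$. The set $I_H(X)$ is not empty, since $D$ has no non-trivial rational action of $\C^*$. For a diagonal action on $(\PP^1)^n$ this set is empty, because the fixed threefolds are toric. So $H$ is not diagonalisable, and neither is $\Z{m}\times H$.
\end{proof}

\begin{proof}[Proof of Theorem 4]
Section \ref{Sec:Conic} applies to the function field $K$ of the Fano variety. We have $K=K_0(z_1,\dots,z_k)$, where $K_0$ is either $\C$ or rational by \eqref{eq:forms}.
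\end{proof}

\section{Appendix -- The base of a bounded fibration}
\emph{We prove Lemma \ref{Lem:base}. All bounds depend only on $d$ and $\eps$.}

\medskip
We may assume that $d'=\dim V'\geq1$. Two elementary facts will be used, for a normal projective variety $U$ of dimension $s\geq1$ with a very ample divisor $H$.
\begin{itemize}
\item[(a)] We have $\deg(-K_U)\leq(s-1)H^s+2$, by adjunction on a general curve section.
\item[(b)] If $D\geq0$, then $(\deg D)H-D$ is $\Q$-linearly equivalent to an effective divisor. Indeed, a prime divisor of degree $j$ lies on a hypersurface of degree $j$ which does not contain $U$.
\end{itemize}

\emph{Step 1. The pair $(V',0)$ is $\delta_1$-Fano, for a fixed $\delta_1$.}

Let $\Theta$ be the divisor given on $V$. As it is big, $\Theta\sim_\Q f^*H_0+E$ for some small ample $\Q$-divisor $H_0$ and some $E\geq0$. For small rational $s>0$, put $\Theta_s=(1-s)\Theta+sE$. Then $(V,\Theta_s)$ is $\frac\eps2$-lc and $K_V+\Theta_s\sim_\Q-sf^*H_0$.

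By (B5), we have $K_{V'}+B'+M'+sH_0\sim_\Q0$, where $(V',B'+M')$ is generalised $2\delta_1$-lc for a fixed $\delta_1$. On a resolution where the moduli part is nef, its sum with the pull-back of $sH_0$ is nef and big. This sum is equivalent to an effective divisor which lowers the log discrepancies by a factor of at most $2$. Pushing it forward and adding $B'$, we get a big divisor $\Theta'\sim_\Q-K_{V'}$ with $(V',\Theta')$ $\delta_1$-lc.

By (B1), we may fix a very ample divisor $H$ of bounded degree on $V'$.

\medskip
\emph{Step 2. The degree of $\Sigma'$ is bounded.}

For $H$ general in its linear system, the pair $(V,\Theta+\frac12f^*H)$ is $\eps$-lc, and its log canonical divisor is equivalent to $\frac12f^*H$. By (B4), there is a very ample divisor $A$ on $V$ for which $V$, $\Sigma$ and $f^*H$ have bounded degrees. By (b), the degrees of $V$ and $\Sigma$ with respect to $A+f^*H$ are bounded too.

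Taking graphs, we see that the triples $(V,\Sigma,f)$ belong to finitely many families of finite type. In each family, the points of $V'$ whose fibre is contained in $\Sigma$ or is not geometrically integral form a constructible set. The closure of this set in each $V'$ therefore has bounded total degree. It is a proper subset of $V'$ and contains $\Sigma'$, which proves the assertion.

\medskip
\emph{Step 3. There is a divisor $D\sim_\Q-K_{V'}$ with $D\geq\gamma\Sigma'$, for a fixed $\gamma>0$.}

Apply (B2) to the anticanonical model of $V'$. For some bounded $l$, the system $|{-lK_{V'}}|$ defines a birational map. Let $N$ be its moving part, on a resolution where it has no base points. Then $N^{d'}\geq1$, and $N\cdot H^{d'-1}$ is at most a fixed number $C$, by (a). The Khovanskii--Teissier inequalities give $N^{d'-1}\cdot H\leq C^{d'-1}$.

By Siu's criterion \cite[Theorem 2.2.15]{La}, the divisor $N-\lambda H$ is big for $\lambda<1/(d'C^{d'-1})$. So $-lK_{V'}-\lambda H$ is $\Q$-linearly equivalent to an effective divisor, for a fixed rational $\lambda>0$. We conclude by Step 2 and (b).

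\medskip
\emph{Step 4. Conclusion.}

Let $V''\to V'$ be a small $\Q$-factorialisation, and keep the names $\Theta'$ and $D$ for the strict transforms. By (B1), (a) and (b), the variety $V''$ has a very ample divisor $H''$ of bounded degree with $H''-\Theta'$ and $H''-D$ pseudo-effective. By (B3), the pair $(V'',\Theta'+tD)$ is log canonical, for a fixed rational $t\in(0,1]$. So $(V'',\Theta'+\frac t2D)$ is $\frac{\delta_1}2$-lc.

The divisor $(1-\frac t2)\Theta'+\frac t2D$ is smaller, and it is equivalent to $-K_{V''}$. It therefore defines a $\frac{\delta_1}2$-lc pair on $V'$ as well. It is big and contains $\frac{t\gamma}2\Sigma'$. Any rational $\delta\leq\min\{\delta_1/2,\,t\gamma/2\}$ is suitable. \qed

\end{document}
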